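\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{sublemma}{Sublemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\title{Local limit theorems with exceptional exponents on higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local limit theorem for a class of symmetric, finitely supported random walks on any cocompact lattice in $\SL_d(\R)$, $d\ge 11$. The exponent is $(d-1)/2$ instead of Bougerol's $(d^2-1)/2$, which disproves a conjecture stated by Gou\"ezel. The proof rests on a smooth tail estimate for the excursions of the walk away from a maximal abelian subgroup.
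\end{abstract}

\section{Introduction and main results}

Let $\mu$ be a finitely supported probability measure on a group $\Gamma$. It is called \emph{admissible} if its support generates $\Gamma$ as a semigroup. Write $p_n(x,y)=\mu^{*n}(x^{-1}y)$, $\rho=\limsup_n p_n(e,e)^{1/n}$ and $R=1/\rho$. The local limit problem asks for the asymptotics of $p_n(e,e)$.

For absolutely continuous measures on a semisimple Lie group, Bougerol~\cite{Bou} showed that the probability of returning to a fixed neighbourhood of the identity behaves like $c\rho^nn^{-a}$, with $a$ determined by the group. One has $a=3/2$ in rank one and $a=(d^2-1)/2$ for $\SL_d(\R)$. The introduction of~\cite{Go14} conjectures that random walks on cocompact lattices obey the same law, with the same $a$. For symmetric walks in rank one this is proved in~\cite{GL,Go14}. Here we show that the conjecture is false in higher rank.

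\begin{thm}\label{thm-lat}
Let $d\ge 11$ and let $\Gamma$ be any cocompact lattice in $\SL_d(\R)$. There exist a symmetric, admissible, finitely supported measure $\mu$ on $\Gamma$ and $c>0$ such that
\[
p_n(e,e)\sim c\,\rho^n\,n^{-(d-1)/2}\quad\text{as }n\to\infty.
\]
\end{thm}

The conjecture cannot be repaired by changing the value of $a$. Let $\mathcal D$ be a central simple $\Q$-algebra with $\mathcal D\otimes\R\cong M_d(\R)$, let $\mathcal O$ be an order in $\mathcal D$, and let $\mathcal O^1$ be its group of elements of reduced norm $1$. This is a lattice in $\SL_d(\R)$, cocompact when $\mathcal D$ is a division algebra. Another example is $\mathcal O^1=\SL_d(\Z)$.

\begin{thm}\label{thm-many}
Let $d\ge 11$ and let $\Gamma$ have finite index in $\mathcal O^1$. For every integer $r$ with $\lfloor d/2\rfloor+5\le r\le d-1$, there exist a symmetric, admissible, finitely supported measure $\mu$ on $\Gamma$ and $c>0$ such that
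$p_n(e,e)\sim c\,\rho^n\,n^{-r/2}$.
\end{thm}

So for $d\ge13$ several exponents occur on the same lattice.

Both theorems come from an abstract result. Let $\Gamma$ be generated by a finite symmetric set $S$, with word length $|x|$ and distance $\dist(x,y)=|x^{-1}y|$. Let $A$ be an abelian subgroup; by a \emph{coset} we always mean a set $xA$. We assume the following, for some $C_0\ge1$.

\begin{itemize}
\item[(H0)] There is a homomorphism $\phi:A\to\R^r$, $r\ge7$, with finite kernel, such that $\phi(A)$ is a lattice in $\R^r$ and $|\phi(a)|\le C_0|a|$.
\item[(H1)] For each coset $xA\ne A$ and each $D\ge1$, the set $\{y\in xA:\dist(y,A)\le D\}$ has diameter at most $C_0D$.
\item[(H2)] There is a function $\delta:\Gamma\to[1,\infty]$, equal to $\infty$ on $A$, such that
\begin{itemize}
\item[(i)] $\min\{\delta(x),\delta(y)\}\le C_0\dist(x,y)$ whenever $xA\ne yA$;
\item[(ii)] for all $x\in\Gamma$ and $D,L\ge1$,
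\[
\#\{y\in xA:\dist(x,y)\le L,\ \delta(y)\le D\}\le C_0D^5L^{r-5}.
\]
\end{itemize}
\end{itemize}

We call $\delta$ the \emph{depth}. By (i), deep points of different cosets are far apart. By (ii), the shallow points of a coset form a set of codimension at least $5$.

The hypotheses do not depend on the choice of $S$. We may therefore fix a symmetric probability measure $\mu_0$ on $A$, with $\mu_0(e)>0$, whose support generates $A$ and lies in $S\cup\{e\}$. For $0<\eps\le\frac12$, let $\cM_\eps$ be the set of symmetric probability measures $\mu$ on $S\cup\{e\}$ with
\[
\mu\ge\tfrac12\mu_0,\qquad \mu(\Gamma\setminus A)\le\eps.
\]
Among the symmetric probability measures on $S\cup\{e\}$, the set $\cM_\eps$ has nonempty interior. In particular it contains admissible measures.

Let $(X_n)$ be the $\mu$-walk started at $e$. Our `smooth tail' estimate concerns
\[
\kappa_n=R^n\,\PP(X_1,\dots,X_{n-1}\notin A,\ X_n\in A),\qquad n\ge1.
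\]

\begin{thm}\label{thm-tail}
Assume (H0)--(H2). There exist $\eps_0,C>0$ such that for all $\eps\le\eps_0$ and $\mu\in\cM_\eps$,
\[
\sum_{n\ge1}\kappa_n=1\qquad\text{and}\qquad \kappa_n\le C\eps^2n^{-r/2}\quad\text{for }n\ge2.
\]
\end{thm}

\begin{thm}\label{thm-llt}
Assume (H0)--(H2). If $\eps$ is sufficiently small, then for each $\mu\in\cM_\eps$ there exists $c>0$ such that $p_n(e,e)\sim c\,\rho^nn^{-r/2}$.
\end{thm}

\begin{rmk}
The proof shows that a walk conditioned to return at time $n$ spends more than half of its time in a single coset, with probability tending to $1$. We prove nothing for $3\le d\le10$, nor for measures that are not concentrated near $A$.
\end{rmk}

The method adapts the scheme of Terhesiu~\cite{Ter} for $\Z$-extensions of semiflows, which builds on Thomine~\cite{Tho}. In that scheme, returns are described by integrating over the dual group a renewal function perturbed in both time and displacement. Local asymptotics then follow from a smooth tail bound on the return time, after separating off one long piece as in~\cite{Don,Go11}. By Theorem~\ref{thm-tail}, the $R$-weighted walk induced on $A$ is an extension of this type: the roof function is the duration of an excursion and the displacement lies in $A$. In our setting the law of the roof function is not known in advance. We obtain its smooth tail from a bound on return probabilities, and we close the resulting circle by a continuity argument of the kind used with the lace expansion~\cite{Sla}.

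The closest earlier results are of two kinds:
a) Cartwright~\cite{Ca88,Ca89} discovered that a walk on a free product can inherit the exponent $r/2$ of a factor $\Z^r$, $r\ge5$; see~\cite{CG} for a classification and~\cite{DPT} for relatively hyperbolic groups.
b) Isotropic walks on affine buildings have Bougerol's exponent~\cite{Par}.
The arguments in a) use the tree-like arrangement of the cosets, and they do not apply to higher rank lattices, which are not relatively hyperbolic~\cite{BDM}. Our substitute is Lemma~\ref{lem-chain}, a norm estimate in the spirit of Haagerup's inequality~\cite{Haa}. We know of no earlier local limit theorem for a finitely supported admissible walk on a lattice in $\SL_d(\R)$, $d\ge3$.

\medskip\noindent{\bf Notation:}
Put $\alpha=r/2>3$. The expression $a\ll b$ means $a\le Cb$. Unless stated otherwise, constants depend only on the data in (H0)--(H2) and on $\mu_0$. A \emph{dyadic} number is one of $1,2,4,\dots$. By (H0), $\#\{a\in A:|a|\le L\}\ll L^r$ for $L\ge1$. Operator norms are taken on $\ell^2$. The results quoted from the literature are stated in Appendix~\ref{app}.

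\section{Strategy and proof of Theorem~\ref{thm-tail}}\label{sec-strat}

In Sections~\ref{sec-strat}--\ref{sec-llt}, (H0)--(H2) hold and $\mu\in\cM_\eps$. The Markov operator $P$ on $\ell^2(\Gamma)$ is self-adjoint with nonnegative kernel, so $\rho=\|P\|$ is the top of its spectrum. Hence $G_z=\sum_nz^nP^n$ satisfies
\begin{equation}\label{eq-Gnorm}
\|G_z\|=(1-z\rho)^{-1},\qquad 0<z<R.
\end{equation}
Since $A$ is abelian,
\begin{equation}\label{eq-amen}
\text{convolution by $f\ge0$ on $\ell^2(A)$ has norm }\textstyle\sum_af(a).
\end{equation}
Compressing $P$ to $\ell^2(A)$ gives $\rho\ge\mu(A)\ge\frac12$. Thus $1\le R\le2$.

Fix $z\in[\frac12,R]$. The \emph{weight} of a path of duration $n$ is $z^n$ times its probability. An \emph{excursion} is a path of duration $n\ge1$ that is in $A$ exactly at times $0$ and $n$. For $a\in A$, let $g_n(a)=z^np_n(e,a)$, and let $k_n(a)$ be the weight of the excursions of duration $n$ from $e$ to $a$. Set
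\[
g=\sum_{n\ge0}g_n,\qquad u_n=\sum_{a\in A}g_n(a),\qquad \kappa_n=\sum_{a\in A}k_n(a).
\]
For $z=R$ this is the sequence $\kappa_n$ of the introduction. Cutting a path at its visits to $A$ gives
\begin{equation}\label{eq-ren}
g_n=\sum_{l\ge1}\ \sum_{n_1+\dots+n_l=n}k_{n_1}*\dots*k_{n_l},\qquad n\ge1.
\end{equation}
So $(u_n)$ is the renewal sequence of $(\kappa_n)$. For $z<R$, \eqref{eq-amen} gives $\sum_nu_n\le\|G_z\|<\infty$. Letting $z$ increase to $R$, we see that $\sum_n\kappa_n\le1$ for all $z\le R$.

Let $\hat A$ be the dual group, with Haar probability $d\theta$, and write $\hat f(\theta)=\sum_af(a)\theta(a)$. Then~\eqref{eq-ren} takes the form
\[
\sum_{n\ge0}w^ng_n(a)=\int_{\hat A}\Big(1-\sum_{n\ge1}w^n\hat k_n(\theta)\Big)^{-1}\overline{\theta(a)}\,d\theta,\qquad |w|<1,
\]
which is the analogue of the identity used in~\cite{Tho,Ter}. Put $s(\theta)=\frac14(1-|\hat\mu_0(\theta)|)$. Since $k_1\ge\frac14\mu_0$,
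\begin{equation}\label{eq-defect}
\sum_{n\ge1}|\hat k_n(\theta)|\le1-s(\theta).
\end{equation}
The group $\hat A$ is a compact Lie group of dimension $r$. The characters $\theta_\sigma=e^{i\sigma\cdot\phi}$, with $\sigma\in\R^r$ small, form a neighbourhood of the trivial character. By the assumptions on $\mu_0$, $s$ vanishes only at the trivial character, and $|\sigma|^2\ll s(\theta_\sigma)$ for small $\sigma$.

The argument is organised around the quantity
\[
B(z)=\sup_{n\ge0}\ \sup_{a\in A}\ (1+n)^\alpha g_n(a).
\]
The first proposition passes from a smooth tail to a bound on $B(z)$, and the second goes back. The third shows that no mass is lost at $z=R$.

\begin{prop}\label{prop-1}
There exists $B_0$ such that $B(\frac12)\le B_0$ and the following holds for $z\in[\frac12,R]$. If $\kappa_n\le n^{-\alpha}$ for all $n\ge2$, then $B(z)\le B_0$.
\end{prop}

\begin{prop}\label{prop-2}
There exist $C_1,\eps_1>0$ such that the following holds for $\eps\le\eps_1$ and $z\in[\frac12,R]$. If $B(z)\le2B_0$, then $\kappa_n\le C_1\eps^2n^{-\alpha}$ for all $n\ge2$.
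\end{prop}

\begin{prop}\label{prop-3}
There exists $\eps_2>0$ such that if $\eps\le\eps_2$ and $B(R)\le2B_0$, then $\sum_n\kappa_n=1$ for $z=R$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-tail}]
Choose $\eps_0\le\min\{\eps_1,\eps_2\}$ with $C_1\eps_0^2\le1$. Since $p_n(e,a)\le\rho^n$, the function $B$ is finite and continuous on $[\frac12,R)$. By Propositions~\ref{prop-1} and~\ref{prop-2}, it takes no value in $(B_0,2B_0]$. As $B(\frac12)\le B_0$, we have $B(z)\le B_0$ for all $z\in[\frac12,R)$. Letting $z\to R$ for fixed $n$ and $a$, we get
\begin{equation}\label{eq-BR}
B(R)\le B_0.
\end{equation}
Now apply Propositions~\ref{prop-2} and~\ref{prop-3} with $z=R$.
\end{proof}

Propositions~\ref{prop-2} and~\ref{prop-3} are proved in Section~\ref{sec-props}. The remaining one is short.

\begin{proof}[Proof of Proposition~\ref{prop-1}]
Fix a nontrivial $\theta$. Write $s=s(\theta)$ and $q_j=|\hat k_j(\theta)|$, and let $(v_n)$ be the renewal sequence of $(q_j)$. Then $|\hat g_n(\theta)|\le v_n$ by~\eqref{eq-ren}. Also $q_j\le j^{-\alpha}$ for all $j\ge1$, and $\sum_nv_n\le1/s$ by~\eqref{eq-defect}.

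For $n\ge1$, $v_n$ is a sum over compositions $n=n_1+\dots+n_l$. Those with a part larger than $n/r$ contribute at most $(\sum_iv_i)^2\sup_{j>n/r}q_j\le s^{-2}(r/n)^\alpha$.

For the others, define $\lambda$ by $e^{\lambda n/r}=1+sn/(2r)$. By convexity, $e^{\lambda j}\le1+js/2$ for $j\le n/r$. Since $\sum_jjq_j\le\sum_jj^{-2}<2$, we get $\sum_{j\le n/r}q_je^{\lambda j}\le1$. The renewal sequence of a sub-probability is at most $1$, so these compositions contribute at most $e^{-\lambda n}$. By Fourier inversion,
\[
g_n(a)\le\int_{\hat A}\Big\{\Big(\frac rn\Big)^\alpha s(\theta)^{-2}+\Big(1+\frac{ns(\theta)}{2r}\Big)^{-r}\Big\}\,d\theta\ll n^{-\alpha},
\]
where we used $r>4$. Finally, $B(\frac12)\le\sup_n(1+n)^\alpha2^{-n}$, so it remains to take $B_0$ large enough.
\end{proof}

\section{Estimates for chains of cosets}\label{sec-chain}

A \emph{chain} of length $m\ge1$ is a sequence $(x_1,y_1,\dots,x_m,y_m)$ in $\Gamma$ such that $y_i\in x_iA$, the cosets $x_1A,\dots,x_mA$ are distinct, and $y_i^{-1}x_{i+1}\in S$ for $i<m$. A \emph{closed chain} is a chain whose cosets all differ from $A$, together with points $y_0,x_{m+1}\in A$ such that $y_0^{-1}x_1$ and $y_m^{-1}x_{m+1}$ lie in $S$. We write $a_i=x_i^{-1}y_i\in A$.

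Given functions $f_1,\dots,f_m\ge0$ on $A$, assign to a chain, closed or not, the weight $\prod_if_i(a_i)$. Let $W(f_1,\dots,f_m)$ be the operator whose kernel at $(x,y)$ is the total weight of the chains with $x_1=x$ and $y_m=y$. Let $Z(f_1,\dots,f_m)$ be the total weight of the closed chains with $y_0=e$. Put
\[
\gamma=\tfrac{12}5,\qquad \gamma'=\tfrac{r-5}2,\qquad\text{so that}\quad 2\gamma+2\gamma'=r-\tfrac15.
\]

\begin{lemma}\label{lem-chain}
There exists $C$ with the following property. Let $L_1,\dots,L_m$ be dyadic and let $f_i$ be supported in $\{|a|\le L_i\}$. Set $L_*=\max_iL_i$ and $\Pi=\prod_i\|f_i\|_\infty L_i^{r-\gamma}$. Then
\begin{itemize}
\item[i)] $\|W(f_1,\dots,f_m)\|\le C^mL_*^{\gamma}\,\Pi$;
\item[ii)] $Z(f_1,\dots,f_m)\le C^mL_*^{-\gamma-2\gamma'}\,\Pi$.
\end{itemize}
\end{lemma}

The trivial bound has $L_i^r$ in place of $L_i^{r-\gamma}$. The gain arises because, of two long moves in nearby cosets, one must start or end at a shallow point. The first sublemma adds up these gains over all scales.

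\begin{sublemma}\label{sub-1}
Let $K\ge1$, $L_1,\dots,L_m\ge1$ and $\delta_i^\pm\in[1,\infty]$. Suppose that
\[
\min\{\delta_i^+,\delta_j^-\}\le K\Big(1+\sum_{i<l<j}L_l\Big)
\]
for every pair $i<j$ such that $L_l<\min\{L_i,L_j\}$ for all $i<l<j$. Then
\[
\prod_{i=1}^m\min\Big\{1,\frac{\delta_i^-}{L_i}\Big\}\min\Big\{1,\frac{\delta_i^+}{L_i}\Big\}\le(2Ke^{2K})^m\,\frac{\max_iL_i}{\prod_iL_i}.
\]
\end{sublemma}

\begin{proof}
The left side equals $\exp(-\int_1^\infty H(w)\,dw/w)$, where
\[
H(w)=\#\{i:\delta_i^-\le w<L_i\}+\#\{i:\delta_i^+\le w<L_i\}.
\]
Fix $w\ge2K$ and let $N(w)$ be the number of indices with $L_i>w$. These indices form $(N(w)-1)_+$ consecutive pairs $i<j$, and the hypothesis applies to each pair. If $\sum_{i<l<j}L_l\le w/(2K)$, then $\delta_i^+\le w$ or $\delta_j^-\le w$. Different pairs of this kind give different contributions to $H(w)$. The number of other pairs is at most $(2K/w)\sum_{L_l\le w}L_l$. Hence
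\[
H(w)\ge(N(w)-1)_+-\frac{2K}{w}\sum_{L_l\le w}L_l\qquad\text{for }w\ge2K.
\]
We have $\int_1^\infty(N(w)-1)_+\,dw/w=\log(\prod_iL_i/\max_iL_i)$, and the range $1\le w\le2K$ accounts for at most $m\log(2K)$ of this. The subtracted term has integral at most $\sum_l2KL_l\int_{L_l}^\infty w^{-2}\,dw=2Km$.
\end{proof}

Let $\Delta(x)=\dist(x,A)$ for $x\notin A$, and $\Delta=\infty$ on $A$. For dyadic $L$ define
\[
\omega_L(x)=\min\{1,\delta(x)/L\}^{\gamma}\,\min\{1,\Delta(x)/L\}^{\gamma'}\in(0,1].
\]

\begin{sublemma}\label{sub-2}
Let $f\ge0$ be supported in $\{a\in A:|a|\le L\}$. The operator on $\ell^2(\Gamma)$ with kernel $\omega_L(x)^{-1}f(x^{-1}y)\omega_L(y)^{-1}$ has norm $\ll\|f\|_\infty L^r$.
\end{sublemma}

\begin{proof}
By the Schur test with test function $\omega_L^{-1}$, it suffices to show that
\begin{equation}\label{eq-omega}
\sum_{y\in xA,\ \dist(x,y)\le L}\omega_L(y)^{-2}\ll L^r\qquad\text{for all }x\in\Gamma.
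\end{equation}
This is clear when $xA=A$, since $\omega_L=1$ there.

Let $xA\ne A$. Group the points $y$ by the least dyadic numbers $D\ge\min\{\delta(y),L\}$ and $E\ge\min\{\Delta(y),L\}$. Each group has diameter $\ll E$, by (H1) if $E<L$ and trivially if $E=L$. So it has $\ll E^r$ elements. If $D<E$, then $\delta\le D$ on the group, and (H2)(ii) improves the count to $\ll D^5E^{r-5}$. Since $0<2\gamma<5$, the sum in~\eqref{eq-omega} is
\[
\ll\sum_{D,E\le L}\Big(\frac LD\Big)^{2\gamma}\Big(\frac LE\Big)^{2\gamma'}E^r\min\Big\{1,\frac DE\Big\}^5
\ll\sum_{E\le L}\Big(\frac LE\Big)^{r-1/5}E^r\ll L^r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-chain}]
Let $F_i$ be the operator of Sublemma~\ref{sub-2} for $f_i$ and $L_i$. Let $J$ be the adjacency operator of the Cayley graph, so $\|J\|\le\#S$. The weight of a chain equals
\[
\Omega\prod_iF_i(x_i,y_i),\qquad\text{where}\quad\Omega=\prod_i\omega_{L_i}(x_i)\,\omega_{L_i}(y_i).
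\]
If the weight is nonzero, then
\begin{equation}\label{eq-gap}
\dist(y_i,x_j)\le1+2\sum_{i<l<j}L_l\qquad\text{for }i<j.
\end{equation}

{\bf Proof of i).} The cosets of a chain are distinct. By (H2)(i) and~\eqref{eq-gap}, Sublemma~\ref{sub-1} applies with $\delta_i^-=\delta(x_i)$, $\delta_i^+=\delta(y_i)$ and $K=2C_0$. It gives $\Omega\le C^mL_*^\gamma\prod_iL_i^{-\gamma}$. Having used the distinctness of the cosets, we now drop it. The kernel of $W$ is at most $C^mL_*^\gamma\prod_iL_i^{-\gamma}$ times that of $F_1JF_2\cdots JF_m$, and Sublemma~\ref{sub-2} gives i).

{\bf Proof of ii).} For a closed chain, \eqref{eq-gap} holds for $0\le i<j\le m+1$. Add the indices $0$ and $m+1$, with $L_0=L_{m+1}=L_*$ and $\delta_0^\pm=\delta_{m+1}^\pm=\infty$. The pair $(0,m+1)$ is exempt from the hypothesis of Sublemma~\ref{sub-1}, because some intermediate $L_l$ equals $L_*$. All other pairs satisfy it, because $\delta=\infty$ on $A$. So the factors of $\Omega$ involving $\delta$ have product at most $C^mL_*^{-\gamma}\prod_{i=1}^mL_i^{-\gamma}$.

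Next put $\Lambda_i=1+2\sum_{1\le l\le i}L_l$. Then $\Delta(x_i)\le\Lambda_{i-1}$ and $\Lambda_i\le3\max\{\Lambda_{i-1},L_i\}$. Hence
\[
\prod_{i=1}^m\min\{1,\Delta(x_i)/L_i\}\le\prod_{i=1}^m\frac{3\Lambda_{i-1}}{\Lambda_i}\le\frac{3^m}{L_*}.
\]
Reading the chain backwards gives the same bound for the points $y_i$. Altogether, $\Omega\le C^mL_*^{-\gamma-2\gamma'}\prod_{i=1}^mL_i^{-\gamma}$.

Consider the kernel on $A\times A$ given by the total weight of the closed chains with prescribed $(y_0,x_{m+1})$. It is invariant under translation by $A$, so its norm is $Z(f_1,\dots,f_m)$ by~\eqref{eq-amen}. It is bounded by $C^mL_*^{-\gamma-2\gamma'}\prod_{i=1}^mL_i^{-\gamma}$ times the kernel of $JF_1J\cdots F_mJ$. Sublemma~\ref{sub-2} gives ii).
\end{proof}

\section{Proofs of Propositions~\ref{prop-2} and~\ref{prop-3}}\label{sec-props}

In this section $z\in[\frac12,R]$ and $B(z)\le2B_0$.

We first split $g$ by scale. The \emph{size} of a pair $(n,a)$ is the least dyadic $L\ge\max\{\sqrt n,|a|\}$. Let $f_L(a)$ be the sum of $g_n(a)$ over those $n$ for which $(n,a)$ has size $L$. Then $g=\sum_Lf_L$, and $f_L$ is supported in $\{|a|\le L\}$. We claim that
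\begin{equation}\label{eq-fL}
\|f_L\|_\infty\ll L^{21/10-r},\qquad\text{that is,}\qquad\|f_L\|_\infty L^{r-\gamma}\ll L^{-3/10}.
\end{equation}
This is clear for $L=1$. Let $L\ge2$ and $b=1/(5r)$. The terms with $n\ge(L/2)^{2-b}$ contribute $\ll L^{(2-b)(1-\alpha)}\le L^{21/10-r}$. There are at most $L^2$ other terms, and for them $|a|>L/2$. Since $z\rho\le1$, the Carne--Varopoulos bound~\eqref{eq-CV} shows that each is at most $2\exp(-\frac12(L/2)^b)$. This proves~\eqref{eq-fL}.

Next we associate a chain with each path, by erasing loops at the level of cosets. Let $x_1$ be the starting point, and let $y_1$ be the position at the last visit to $x_1A$. If the path continues, let $x_2$ be the next position, let $y_2$ be the position at the last visit to $x_2A$, and so on. The path consists of pieces from $x_i$ to $y_i$, of durations $n_i\ge0$, joined by single steps. The possible $i$th pieces have total weight at most $g_{n_i}(a_i)$. Each joining step changes the coset, so it has weight at most $z\eps\le2\eps$. Therefore, as kernels,
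\begin{equation}\label{eq-erase}
G_z\le\sum_{m\ge1}(2\eps)^{m-1}W(g,\dots,g)\qquad(m\text{ arguments}).
\end{equation}

For an excursion of duration $n\ge2$, apply the same procedure between times $1$ and $n-1$. This gives a closed chain with $m+1$ joining steps and $\sum_i(n_i+1)=n-1$. Some index $p$ has $n_p+1\ge n/(2m)$, so
\begin{equation}\label{eq-exc}
\kappa_n\le\sum_{m\ge1}(2\eps)^{m+1}\sum_{p=1}^m\ \sum_{\substack{\text{closed chains}\\ y_0=e}}\ \sum_{(n_l)_{l\ne p}}1_{\{n_p+1\ge n/(2m)\}}\,g_{n_p}(a_p)\prod_{l\ne p}g_{n_l}(a_l).
\end{equation}
Here $n_p=n-m-1-\sum_{l\ne p}n_l$ is determined by the other durations. This is what makes the estimate local in $n$.

Let $Z_{m,p}=Z(g,\dots,g,1_A,g,\dots,g)$, with $m$ arguments and the constant function $1_A$ in position $p$.

\begin{lemma}\label{lem-Z}
There exists $C$ such that $Z_{m,p}\le C^m$ for all $1\le p\le m$.
\end{lemma}

\begin{proof}
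Expand $g=\sum_Lf_L$ in each position $l\ne p$, and fix the sizes $L_l$. By~\eqref{eq-gap}, both $x_p$ and $y_p$ are within $D=1+2\sum_{l\ne p}L_l$ of $A$. By (H1), $|a_p|\le C_0D$. So we may replace $1_A$ by the indicator of $\{|a|\le L_p\}$, where $L_p$ is the least dyadic number that is at least $C_0D$. Then $L_p=L_*$ and $L_p\ll m\prod_{l\ne p}L_l$. By Lemma~\ref{lem-chain} ii) and~\eqref{eq-fL}, this choice of sizes contributes at most
\[
C^mL_p^{r-2\gamma-2\gamma'}\prod_{l\ne p}L_l^{-3/10}=C^mL_p^{1/5}\prod_{l\ne p}L_l^{-3/10}\le(C')^m\prod_{l\ne p}L_l^{-1/10}.
\]
Sum over the dyadic numbers $L_l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-2}]
In~\eqref{eq-exc} we have $g_{n_p}(a_p)\le2B_0(2m/n)^\alpha$. Hence
\[
\kappa_n\le2B_0\,n^{-\alpha}\sum_{m\ge1}(2\eps)^{m+1}(2m)^\alpha\sum_{p=1}^mZ_{m,p}.
\]
By Lemma~\ref{lem-Z}, the series is $\ll\eps^2$ for small $\eps$.
\end{proof}

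\begin{proof}[Proof of Proposition~\ref{prop-3}]
Take $z=R$ and suppose that $\sum_n\kappa_n<1$. By Proposition~\ref{prop-2}, $\sum_nn^2\kappa_n<\infty$. Differentiating $\sum_nu_nw^n=(1-\sum_n\kappa_nw^n)^{-1}$ twice and letting $w\uparrow1$, we get $\sum_nn^2u_n<\infty$.

Let $M$ be dyadic and let $F$ be the operator with kernel $\sum_{L>M}f_L(x^{-1}y)$. A pair $(n,a)$ of size greater than $M$ has either $n>M^{3/2}$, or $n\le M^{3/2}$ and $|a|>M$. Using~\eqref{eq-CV} in the second case, together with $g_n(a)=0$ for $|a|>n$, we obtain
\[
\|F\|\le\sum_{n>M^{3/2}}u_n+CM^{3(r+1)/2}e^{-\sqrt M/2}\le C_\mu M^{-3},
\]
where $C_\mu$ may depend on $\mu$ but not on $M$. Next, let
\[
U=\sum_{m\ge1}(2\eps)^{m-1}\sum_{L_1,\dots,L_m\le M}W(f_{L_1},\dots,f_{L_m}).
\]
By Lemma~\ref{lem-chain} i) and~\eqref{eq-fL}, $\|U\|\ll M^{12/5}$ for small $\eps$. Put $V=2\eps J$ and $U'=(I+V)(I+U)(I+V)$. Then also $\|U'\|\ll M^{12/5}$.

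In~\eqref{eq-erase}, expand each $g$ by scale and cut the chains at the positions of size greater than $M$. The stretches before, between and after these positions may be empty. Together with the adjacent joining steps, each is dominated by $U'$. Thus, as kernels,
\[
G_R\le\sum_{l\ge0}U'(FU')^l.
\]
Since $12/5<3$, we have $\|FU'\|<1$ for large $M$. So $G_R$ is a bounded operator. As $G_z\le G_R$ for $z<R$, this contradicts~\eqref{eq-Gnorm}.
\end{proof}

\section{Proof of Theorem~\ref{thm-llt}}\label{sec-llt}

From now on $z=R$ and $\eps\le\eps_0$. By Theorem~\ref{thm-tail}, $(n,a)\mapsto k_n(a)$ is a probability distribution. Let $(\tau_l,\xi_l)_{l\ge1}$ be independent with this law, and put
\[
T_l=\tau_1+\dots+\tau_l,\qquad Y_l=\xi_1\cdots\xi_l.
\]
We have $\EE\tau_1^2<\infty$. Decreasing $\eps$ if necessary, we may assume that $\bar\tau=\EE\tau_1\le6/5$. Reversing paths shows that $k_n(a)=k_n(a^{-1})$, and clearly $|\phi(\xi_1)|\le C_0\tau_1$. So $\phi(\xi_1)$ is centred and has a finite covariance matrix $\Sigma$, which is positive definite because $k_1\ge\frac14\mu_0$. In this section constants may depend on $\mu$, except where they multiply $\eps^2$.

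For a path of duration $n$ and a coset $Q$, let $\ell_Q$ be the number of times $0\le t<n$ at which the path is in $Q$. Let $E_n(a;t)$ be the weight of the paths of duration $n$ from $e$ to $a$ with $\ell_Q\le t$ for every $Q$. Put
\[
E(\beta)=\limsup_{n\to\infty}\ n^\alpha\sup_{a\in A}E_n(a;\beta n).
\]
By~\eqref{eq-BR}, $E(\beta)\le B_0$.

\begin{lemma}\label{lem-dom}
If $\eps$ is small enough, then $E(1/2)=0$.
\end{lemma}

\begin{proof}
We show that $E(\beta)\le\frac12E(\beta')$ whenever $\frac12\le\beta<\beta'\le\frac34$. Iterating along an increasing sequence of values of $\beta$ then proves the lemma.

A path counted in $E_n(a;\beta n)$ consists of $\ell_A\le3n/4$ excursions. Put $y=n/(10r)$. The paths whose excursions all have duration at most $y$ have total weight at most
\[
\PP\Big(\sum_{l\le3n/4}\tau_l1_{\{\tau_l\le y\}}\ge n\Big).
\]
The sum has mean at most $9n/10$ and variance $O(n)$. By~\eqref{eq-Ben} with $x=n/10$, this probability is $O(n^{-r})=o(n^{-\alpha})$.

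Every other path has an excursion of duration greater than $y$, say from time $i$ to time $n-j$. Let $\kappa_N(t)$ be the weight of the excursions of duration $N$ from $e$ with $\ell_Q\le t$ for every $Q$. Since $A$ is abelian and $g_i*g_j\le g_{i+j}\le B_0(1+i+j)^{-\alpha}$, these paths have weight at most
\begin{equation}\label{eq-long}
\sum_{i+j<n-y}B_0(1+i+j)^{-\alpha}\,\kappa_{n-i-j}(\beta n).
\end{equation}

Fix $i,j$ and put $N=n-i-j$. The bound~\eqref{eq-exc} for $\kappa_N$ remains true for $\kappa_N(\beta n)$ with $g_{n_p}(a_p)$ replaced by $E_{n_p}(a_p;\beta n)$. Multiply this bound by $n^\alpha$. For large $n$, the factor $n^\alpha E_{n_p}(a_p;\beta n)$ is at most $B_0(4m)^\alpha$ in every nonzero term. So, by Lemma~\ref{lem-Z}, the series is dominated by a convergent series independent of $n$. In any fixed term, $n_p=n-O(1)$, so $\beta n\le\beta'n_p$ for large $n$. By the reverse Fatou lemma,
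\[
\limsup_{n\to\infty}n^\alpha\kappa_{n-i-j}(\beta n)\le E(\beta')\sum_{m\ge1}(2\eps)^{m+1}\sum_{p=1}^mZ_{m,p}\le C\eps^2E(\beta').
\]

In~\eqref{eq-long} we have $n^\alpha\kappa_{n-i-j}\ll1$, because $n-i-j>y$. Also $\sum_{i,j}(1+i+j)^{-\alpha}<\infty$. A second application of the reverse Fatou lemma gives $E(\beta)\le C'\eps^2E(\beta')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-llt}]
The total weight of the loops of duration $n$ at $e$ is $R^np_n(e,e)$. By Lemma~\ref{lem-dom}, up to an error $o(n^{-\alpha})$ we need only count loops that have a coset $Q$ with $\ell_Q>n/2$. Such a coset is unique, so the indicator of its existence equals
\[
\sum_{t=0}^{n-1}\frac{1_{\{\ell_{X_tA}>n/2\}}}{\ell_{X_tA}}.
\]
Restarting a loop at time $t$ and translating it by $X_t^{-1}$ is a weight-preserving bijection. So the $n$ terms above contribute equally. Since $\ell_A$ is the number of excursions in the loop,
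\begin{align}
R^np_n(e,e)&=\sum_{l>n/2}\frac nl\,\PP(T_l=n,\ Y_l=e)+o(n^{-\alpha})\nonumber\\
&=\int_{\hat A}\Phi_n(\theta)\,d\theta+o(n^{-\alpha}),\label{eq-Phi}
\end{align}
where $\Phi_n(\theta)=\sum_{l>n/2}(n/l)\,\EE[\theta(Y_l);T_l=n]$. By~\eqref{eq-defect}, the numbers $|\hat k_j(\theta)|/(1-s(\theta))$ form a sub-probability, whose renewal sequence is at most $1$. Hence
\begin{equation}\label{eq-domin}
|\Phi_n(\theta)|\le2(1-s(\theta))^{n/2}\le2e^{-ns(\theta)/2}.
\end{equation}

Fix $\sigma\in\R^r$, and let $N$ be the first $l$ with $T_l\ge n-n^{1/3}$. If $T_l=n$, then $0\le l-N\le n^{1/3}$ and $|\phi(Y_l)-\phi(Y_N)|\le C_0n^{1/3}$. We now use the renewal facts in Appendix~\ref{app}. Since $N/n\to1/\bar\tau>1/2$ almost surely, the strong Markov property gives
\[
\Phi_n(\theta_{\sigma/\sqrt n})=\bar\tau\,\EE\big[e^{i\sigma\cdot\phi(Y_N)/\sqrt n}\,u_{n-T_N}\big]+o(1),
\]
where $u_j=0$ for $j<0$. Moreover $n-T_N\to\infty$ in probability, so $u_{n-T_N}\to1/\bar\tau$ in probability. By Anscombe's theorem,
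\[
\Phi_n(\theta_{\sigma/\sqrt n})\to\exp\big(-\sigma\cdot\Sigma\sigma/(2\bar\tau)\big).
\]
Near the trivial character, $d\theta=c_A\,d\sigma$ for a constant $c_A>0$. By~\eqref{eq-Phi}, \eqref{eq-domin} and dominated convergence,
\[
n^{r/2}R^np_n(e,e)\to c_A\int_{\R^r}e^{-\sigma\cdot\Sigma\sigma/(2\bar\tau)}\,d\sigma\in(0,\infty).\qedhere
\]
\end{proof}

\section{Verifying (H0)--(H2) for lattices and proof of Theorems~\ref{thm-lat} and~\ref{thm-many}}

\subsection{A criterion for linear groups}

\begin{prop}\label{prop-lin}
Let $\mathbb K\subset\C$ be a number field and let $\Gamma\subset\SL_d(\mathbb K)$ be finitely generated. Let $A$ be the group of diagonal matrices in $\Gamma$, and put $\phi(a)=(\log|a_{11}|,\dots,\log|a_{dd}|)$. Suppose that
\begin{itemize}
\item[(a)] all off-diagonal entries of every $h\in\Gamma\setminus A$ are nonzero;
\item[(b)] $\phi$ has finite kernel and discrete image of rank $r\ge\lfloor d/2\rfloor+5$.
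\end{itemize}
Then (H0)--(H2) hold, with $\R^r$ identified with the span of $\phi(A)$.
\end{prop}

\begin{proof}
In this proof $|h|$ denotes word length and $\|h\|$ denotes matrix norm. Since $r\le d-1$, we have $d\ge11$ and $r\ge10$. There exists $\Lambda$ such that $\|h\|\le e^{\Lambda|h|}$ on $\Gamma$ and
\begin{equation}\label{eq-Liou}
e^{-\Lambda|h|}\le|h_{ij}|\le e^{\Lambda|h|}\qquad\text{for }h\in\Gamma\setminus A,\ i\ne j.
\end{equation}
Only the lower bound needs proof, and it is Liouville's inequality. If $N$ is a common denominator for the entries of the generators, then $N^{|h|}h_{ij}$ is a nonzero algebraic integer. Its conjugates are at most $e^{C|h|}$ in modulus, and its norm is at least $1$ in modulus. The bound on $\|h\|$, together with (b), gives (H0). By (b), we also have $|a|\ll1+|\phi(a)|$ on $A$.

{\bf Verification of (H1).} Let $y$ and $yb$, with $b\in A$, be points outside $A$ and within distance $D$ of $A$. Then $ah'=hb$ for some $a\in A$ and $h,h'\in\Gamma\setminus A$ with $|h|,|h'|\le D$. Comparing entries and using~\eqref{eq-Liou}, we get $|\phi_i(a)-\phi_j(b)|\le2\Lambda D$ for $i\ne j$. As $d\ge3$, any two coordinates of $\phi(b)$ differ by at most $4\Lambda D$. Their sum is $0$, so $|b|\ll D$.

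{\bf Definition of the depth.} Let $q=\lfloor(d-1)/2\rfloor$, let $e_1,\dots,e_d$ be the standard basis of $\C^d$, and put
\[
V_x=x^{-1}\operatorname{span}(e_1,\dots,e_q).
\]
Let $\pi_x$ be the orthogonal projection onto $V_x$. Let $\eta_1(x)$ be the smallest of the numbers $\|e_i-\pi_xe_i\|$, and let $\eta_2(x)$ be the second smallest of the numbers $\|\pi_xe_j\|$, counted with multiplicity. Define
\[
\delta(x)=1-\log\max\{\eta_1(x),\eta_2(x)\}\in[1,\infty].
\]
So $x$ is deep when $V_x$ nearly contains a coordinate axis and nearly lies in two coordinate hyperplanes. Clearly $\delta=\infty$ on $A$.

{\bf Verification of (H2)(i).} Let $h=x^{-1}y\notin A$, so that $V_x=hV_y$. Let $\eta$ be the largest of $\eta_1(x),\eta_2(x),\eta_1(y),\eta_2(y)$. Choose $i$ such that $v=\pi_ye_i$ satisfies $\|v-e_i\|\le\eta$. Then choose $j\ne i$ with $\|\pi_xe_j\|\le\eta$. Since $hv\in V_x$, its $j$th coordinate has modulus at most $\eta\|hv\|\le\eta\|h\|$. Hence $|h_{ji}|\le2\eta\|h\|$. By~\eqref{eq-Liou},
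\[
\min\{\delta(x),\delta(y)\}=1-\log\eta\le1+\log2+2\Lambda|h|\ll\dist(x,y).
\]

{\bf Verification of (H2)(ii).} Fix $x$, and let $a\in A$ satisfy $\delta(xa)\le D$. Choose a $q$-element set $I$ whose Pl\"ucker coordinate for $V_{xa}$ has maximal modulus. Then $V_{xa}$ has a basis
\[
e_i+\sum_{j\notin I}\zeta_{ij}e_j,\qquad i\in I.
\]
Each $\zeta_{ij}$ is, up to sign, a ratio of Pl\"ucker coordinates, and $|\zeta_{ij}|\le1$. Since $V_{xa}=a^{-1}V_x$,
\[
|\zeta_{ij}|=c_{I,i,j}\,e^{\phi_i(a)-\phi_j(a)},
\]
where $c_{I,i,j}$ depends on $x$ but not on $a$. There are two cases.

If $\eta_1(xa)\ge e^{-D}$, then for every $i\in I$ there is $j\notin I$ with $|\zeta_{ij}|\ge e^{-D}/d$.

If $\eta_2(xa)\ge e^{-D}$, note that $\|\pi_{xa}e_j\|\le\sum_{i\in I}|\zeta_{ij}|$ for $j\notin I$. So for all but at most one $j\notin I$ there is $i\in I$ with $|\zeta_{ij}|\ge e^{-D}/d$. There are at least $d-q-1\ge q$ such $j$.

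In both cases we obtain $q$ pairs $(i,j)$, each containing an index that occurs in no other pair, such that
\begin{equation}\label{eq-slab}
|\phi_i(a)-\phi_j(a)+\log c_{I,i,j}|\le D+\log d.
\end{equation}
The corresponding forms $t_i-t_j$ are linearly independent on the hyperplane $\sum_it_i=0$. On the span of $\phi(A)$ they therefore have rank at least
\[
q-(d-1-r)=r-\lfloor d/2\rfloor\ge5.
\]
So the number of $a$ with $|a|\le L$ that satisfy~\eqref{eq-slab} is $\ll D^5L^{r-5}$, uniformly in the constants $c_{I,i,j}$. The number of choices for $I$ and the pairs depends only on $d$.
\end{proof}

\subsection{Choice of the torus}

By Theorem~\ref{thm-llt}, applied to an admissible $\mu\in\cM_\eps$, it remains to realise $\Gamma$ as in Proposition~\ref{prop-lin}.

\begin{proof}[Proof of Theorem~\ref{thm-many}]
By weak approximation, choose a monic polynomial $\Psi\in\Q[X]$ of degree $d$ such that:
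\begin{itemize}
\item it has distinct roots, with exactly $d-1-r$ pairs of non-real roots;
\item it is irreducible over $\Q_p$ for each prime $p$ at which $\mathcal D$ is not split;
\item modulo three further primes it is squarefree, with factorisation types $(d)$, $(d-1,1)$ and $(2,1,\dots,1)$.
\end{itemize}
The last condition forces its Galois group to be $S_d$. The second ensures that the field $\mathbb F=\Q[X]/(\Psi)$ embeds in $\mathcal D$.

Let $\mathbb K\subset\C$ be the splitting field of $\Psi$. Identify $\mathcal D\otimes\mathbb K$ with $M_d(\mathbb K)$ in such a way that $\mathbb F$ is diagonal. Then $\Gamma\subset\SL_d(\mathbb K)$. The diagonal matrix units $\Pi_1,\dots,\Pi_d$ are the primitive idempotents of $\mathbb F\otimes\mathbb K$. The Galois group acts on $\mathcal D\otimes\mathbb K$ through the second factor. It fixes $\Gamma$ and permutes the $\Pi_i$ as $S_d$. So if $\Pi_ih\Pi_j=0$ for some $h\in\Gamma$ and one pair $i\ne j$, the same holds for all pairs $i\ne j$. This is (a).

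The diagonal elements of $\mathcal D$ are those commuting with $\mathbb F$, so $A=\Gamma\cap\mathbb F$. This group has finite index in the unit group of the order $\mathcal O\cap\mathbb F$. The field $\mathbb F$ has $r+1$ archimedean places, so Dirichlet's unit theorem gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lat}]
After conjugation, $\Gamma$ is a finitely generated Zariski dense subgroup of $\SL_d(\mathbb K_0)$ for a number field $\mathbb K_0\subset\R$. By the theorem of Prasad and Rapinchuk, some $h_0\in\Gamma$ has real eigenvalues and a characteristic polynomial with Galois group $S_d$ over $\mathbb K_0$. Let $\mathbb K\subset\R$ be the splitting field.

The Galois group of $\mathbb K/\mathbb K_0$ fixes $\Gamma$ and permutes the spectral projections of $h_0$ as $S_d$. As in the previous proof, (a) holds in an eigenbasis of $h_0$ over $\mathbb K$. In this basis $A$ is the centraliser of $h_0$ in $\Gamma$. It is therefore a cocompact lattice in the diagonal subgroup of $\SL_d(\R)$. So $\phi$ has finite kernel and discrete image of rank $r=d-1$. For $d\ge11$ we have $d-1\ge\lfloor d/2\rfloor+5$, which gives (b).
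\end{proof}

\appendix
\section{Known results used in the proofs}\label{app}

\subsection{Random walks and renewal theory}

The Carne--Varopoulos bound (\cite{Car}, see also~\cite[Chapter 13]{LP}) states that if $\mu$ is symmetric and supported in $S\cup\{e\}$, then
\begin{equation}\label{eq-CV}
p_n(x,y)\le2\rho^n\exp\big(-\dist(x,y)^2/(2n)\big),\qquad n\ge1.
\end{equation}

Bennett's inequality~\cite{Ben} implies that if $\chi_i$ are independent and centred, with $\chi_i\le y$ and $\sum_i\operatorname{Var}\chi_i\le v$, then for $x,y>0$,
\begin{equation}\label{eq-Ben}
\PP\Big(\sum_i\chi_i\ge x\Big)\le\Big(\frac{ev}{xy}\Big)^{x/y}.
\end{equation}

Let $(\tau_l,\chi_l)$ be independent and identically distributed. Assume that $\tau_l$ is a positive integer with finite mean $\bar\tau$ and $\PP(\tau_l=1)>0$, and that $\chi_l\in\R^r$ is centred with covariance $\Sigma$. Let $T_l=\tau_1+\dots+\tau_l$ and $N(t)=\min\{l:T_l\ge t\}$. Then (see~\cite{Gut}):
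\begin{itemize}
\item $\PP(T_l=n\text{ for some }l)\to1/\bar\tau$ as $n\to\infty$;
\item $N(t)/t\to1/\bar\tau$ almost surely, and the family $T_{N(t)}-t$ is tight;
\item $t^{-1/2}\sum_{l\le N(t)}\chi_l$ converges in law to the centred normal distribution with covariance $\Sigma/\bar\tau$ (Anscombe's theorem).
\end{itemize}

\subsection{Lattices}

The group $\mathcal O^1$ is a finitely generated lattice in $\SL_d(\R)$, and it is cocompact if $\mathcal D$ is a division algebra~\cite[Chapter 4]{PlR}. A number field $\mathbb F$ of degree $d$ embeds in $\mathcal D$ if $\mathbb F\otimes\Q_p$ is a field for each prime $p$ at which $\mathcal D$ is not split. This is a consequence of the Albert--Brauer--Hasse--Noether theorem~\cite[Chapter 18]{Pie}.

The next two results are needed only for Theorem~\ref{thm-lat}. A cocompact lattice $\Gamma\subset\SL_d(\R)$, $d\ge3$, is finitely generated, Zariski dense, and conjugate into $\SL_d(\mathbb K_0)$ for a real number field $\mathbb K_0$. Moreover, the centraliser in $\Gamma$ of any of its elements is cocompact in the centraliser in $\SL_d(\R)$. For these facts see~\cite{Rag}.

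Prasad and Rapinchuk~\cite{PR} proved that Zariski dense subgroups contain $\R$-regular elements that are generic, meaning that the Galois group acts on the centralising torus through a group containing the Weyl group. For a finitely generated Zariski dense subgroup of $\SL_d(\mathbb K_0)$, $\mathbb K_0\subset\R$, this provides an element with real eigenvalues whose characteristic polynomial has Galois group $S_d$ over $\mathbb K_0$.

\end{document}
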